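\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\con}{\leftrightarrow}
\newcommand{\Z}{\mathbb Z}
\begin{document}

{\bf Finite-Size Scaling of the Spanning Probability and the}

{\bf Non-Gaussian Percolation Threshold in Two and Three Dimensions}

\bigskip
{\bf \large Article Outline}
\bigskip

Glossary

I. Definition and Introduction

II. Methods

III. Quantities and Lengths

IV. Finite-Size Scaling

V. Cell-to-Cell Renormalisation

VI. Future Directions

\bigskip
{\bf \large Glossary}
\bigskip

{\bf Arm}

An open path that travels at least a given distance from its starting point.

\medskip
{\bf Correlation length}

The length $\xi$ on which connection probabilities decay exponentially below the threshold.

\medskip
{\bf Record}

A radius at which the arm probability, multiplied by a fixed power of the radius, is at least as large as at all smaller radii.

\medskip
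{\bf Spanning probability and spanning threshold}

The first is the probability that an open path joins two opposite faces of a cube. The second is the random concentration at which such a path first appears.

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\section{Definition and Introduction}

The probability that a finite cube is spanned is the basic quantity of finite-size scaling and of the cell renormalisation group, both reviewed by Stauffer \cite{stauffer}. Scaling theory says that it depends only on the ratio of the side of the cube to the correlation length, but leaves the function open. Its derivative was long taken to be Gaussian, until Ziff \cite{ziff} objected; the tails were then studied numerically \cite{nz,oliveira}. Berlyand and Wehr \cite{bw} excluded a Gaussian limit in two dimensions, under assumptions on the correlation length. Ahlberg and Steif \cite{as} obtained the tail exponent $4/3$ for the triangular lattice, without the constant in the exponent or the prefactor. We know of no proof in three dimensions. Here we determine the spanning probability up to constant factors below $p_c$, and we deduce that there is no Gaussian limit.

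We consider bond percolation on $\Z^d$ with $d=2$ or $3$. Each bond carries an independent uniform number in $[0,1]$ and is open if this number is at most $p$. The {\it spanning threshold} $T_L$ is the smallest $p$ for which an open path inside $[0,L]^d$ joins the faces $x_1=0$ and $x_1=L$. The {\it spanning probability} is $R_L(p)=P(T_L\le p)$. With $\tau(x)=P(0\con x)$, the correlation length for $p<p_c$ is defined by
$$1/\xi=-\lim_{n\to\infty}n^{-1}\ln\tau(ne_1). \eqno(1)$$
Fix any $p_0\in(0,p_c)$. Positive constants $c,C$ depend only on $d$ and $p_0$, and $f\asymp g$ means $cg\le f\le Cg$.

\medskip
{\bf Theorem 1.} {\it For all $p_0\le p<p_c$ and all $L\ge1$,}
$$R_L(p)\asymp(1+L/\xi)^{d-1}\,e^{-L/\xi}. \eqno(2)$$

No critical exponent is assumed to exist. If one does assume $\xi\sim A(p_c-p)^{-\nu}$ and the scaling form $R_L(p_c+xL^{-1/\nu})\to\phi(x)$, then Eq.(2) gives
$$\phi(-x)\asymp x^{(d-1)\nu}\exp(-x^\nu/A)\qquad(x\to\infty). \eqno(3)$$

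Now let $F$ be a continuous, strictly increasing distribution function on the real line, with
$$-\ln F(-x)=\Psi(x)+\theta\ln x+O(1)\qquad(x\to\infty), \eqno(4)$$
where $\Psi$ is a polynomial of degree $q\ge1$ and $\theta\ge0$. The Gaussian has $\Psi=x^2/2$ and $\theta=1$. The logistic law and the Gumbel law for minima have $\Psi=x$ and $\theta=0$. The error of the best fit is
$$\Delta_L=\inf_{a\in\mathbb R,\,b>0}\ \sup_{0\le p\le1}\big|R_L(p)-F((p-a)/b)\big|.$$

{\bf Theorem 2.} {\it For every such $F$ we have $\liminf_{L\to\infty}\max(\Delta_L,\Delta_{2L})>0$. In particular, no sequence $(T_L-a_L)/b_L$ converges in distribution to a nondegenerate Gaussian.}

\medskip
The main new case is $d=3$, and the difficulty is uniformity as $p\to p_c$. For fixed $p$, Ornstein-Zernike theory \cite{ci} gives sharp connection probabilities, but its constants depend on $p$. Versions that stay uniform up to $p_c$ are known in the plane \cite{dm} and in high dimensions \cite{ls}. For $d=2$, Eq.(2) is close to the estimates of \cite{dm}, though proved differently.

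We use two recent preprints. Feng \cite{feng} proved a gluing inequality valid on every finite graph. Guo, Li and Zeng \cite{glz} used it to prove quasi-multiplicativity in three dimensions exactly at $p_c$. From the latter we assume only the annulus bound (7), whose proof there invokes a companion paper in preparation. The idea of records and Lemma 1 are also taken from \cite{glz}. We carry these ideas below $p_c$, up to the scale $\xi$, and then find the decay beyond that scale.

\section{Methods}

\subsection{Standard inequalities}

Distances are measured in the norm $|x|=\max_i|x_i|$. We write $B_r(x)$ for the box of radius $r$ around $x$, $B_r=B_r(0)$, and $H_t=\{x:x_1\ge t\}$. The symbol $P_U(X\con Y)$ denotes the probability that an open path with all its sites in $U$ joins the sets $X$ and $Y$. Put
$$W(r,s)=P(B_r\con\{|x|\ge s\}),\qquad\pi(s)=W(0,s),\qquad\Pi(m)=\sum_{j=0}^m\pi(j),$$
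and $v(t)=P(0\con H_t)$. By symmetry, $\pi(s)\le2d\,v(s)$.

From \cite{grimmett}, Chapters 2, 5 and 6, we take the following. The BK inequality bounds the probability of several bond-disjoint connections by the product of their probabilities. On $(0,p_c)$ the function $\xi(p)$ is finite, continuous and increasing, it diverges at $p_c$, and
$$\tau(x)\le e^{-|x|/\xi}. \eqno(5)$$
Summing over a plane shows that $n^{-1}\ln v(n)\to-1/\xi$.

We repeatedly use the following {\it branching argument}. Let $X$ be connected to both $Y$ and $Y'$. Fix a self-avoiding open path from $X$ to $Y$, and follow an open path from $Y'$ until it first meets this path or $X$. Then either the two connections are bond-disjoint, or some site has three bond-disjoint connections to $X$, $Y$ and $Y'$.

\subsection{Three quoted results}

{\bf Gluing} (\cite{feng}, Theorem 2). Take a finite graph with independent bonds of arbitrary probabilities, a site $o$, a set $A\not\ni o$ with $P(o\con A)>0$, and a set $T$. Then
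$$P(o\not\con T\mid o\con A)\le\max_\gamma P(\gamma\not\con T)^{1/3}.$$
Here $\gamma$ runs over self-avoiding paths from $o$ to $A$, regarded as fixed sets of sites which need not be open.

Contract a set $X$, disjoint from $A$, into $o$, and use $1-(1-y)^{1/3}\ge y/3$. For finite $U$, with $\gamma$ running over paths in $U$ from $X$ to $A$, we get
$$P_U(X\con T)\ge\tfrac13P_U(X\con A)\min_\gamma P_U(\gamma\con T). \eqno(6a)$$
Next let $T$ be a new ghost site, joined with probability $\varepsilon$ to each site of a set $V\subset U$. Paths through the ghost are connected to it with probability one, so they do not lower the minimum. The terms of first order in $\varepsilon$ give
$$\sum_{z\in V}P_U(z\con X)\ge\tfrac13P_U(X\con A)\min_\gamma\sum_{z\in V}P_U(z\con\gamma). \eqno(6b)$$

{\bf Annuli.} There is an integer $K\ge3$ such that at $p_c$, and hence for all $p\le p_c$,
$$W(r,Kr)\le1/2\qquad(r\ge1). \eqno(7)$$
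For $d=2$ this is the Russo-Seymour-Welsh theory (\cite{grimmett}, Section 11.7). For $d=3$ it follows from \cite{glz}, Theorem 1.1, which includes the bound $W(r,s)\le C(r/s)^\kappa$ with $\kappa>0$.

\medskip
{\bf Paths are fractal.} Aizenman and Burchard (\cite{ab}, Theorem 1.3) consider random curves for which any $k$ well separated cylinders of a fixed thin shape are all traversed lengthwise with probability at most $C\rho^k$, where $\rho<1$. They prove a capacity bound, and hence a covering bound, in a dimension larger than one. Their hypothesis holds for open paths at $p_c$ by Eq.(7) and independence, since a traversal crosses an annulus around the centre of the cylinder.

The conclusion we need is this. There is $D_0\in(1,2)$ such that for each $\varepsilon>0$ there is $c_\varepsilon>0$ with the following property. For all $1\le r\le n$, with probability at least $1-\varepsilon$, every open path in $B_{3n}$ of diameter at least $n$ meets at least $c_\varepsilon(n/r)^{D_0}$ of the boxes $B_r(y)$, $y\in r\Z^d$. This event is decreasing, so the statement also holds for $p<p_c$.

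\subsection{Hitting a path}

Call sites $w_0,\dots,w_m$ {\it marks} if $|w_i-w_j|\ge|i-j|$. A path that ends at $z$ and starts at distance at least $m$ from $z$ contains marks in $B_m(z)$: take $w_i$ on the path at distance $i$ from $z$.

\medskip
{\bf Lemma 1} (following \cite{glz}, Section 2). {\it Let $w_0,\dots,w_m\in U$ be marks. Let $T$ be a single site, or a set at distance at least $m$ from all the marks. Then}
$$P_U(\{w_0,\dots,w_m\}\con T)\ge\frac1{8\Pi(m)}\sum_{i=0}^mP_U(w_i\con T). \eqno(8)$$

{\it Proof.} Let $h_i=P_U(w_i\con T)$, and let $Z$ count the marks connected to $T$ in $U$. Suppose $w_i$ and $w_j$ are both counted. Fix a self-avoiding open path $\eta$ from $w_i$ to $T$, and follow an open path from $w_j$ up to its first site $b$ in $\eta\cup T$.

If $|b-w_j|\ge|i-j|/2$, then $w_j$ has an arm of that length which is bond-disjoint from $\eta$. Otherwise $b\in\eta$ by the assumption on $T$, and $|b-w_i|\ge|i-j|/2$. Then the part of $\eta$ before $b$ is such an arm from $w_i$, bond-disjoint from a connection of $w_j$ to $T$. By BK,
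$$EZ^2\le\sum_{i,j}(h_i+h_j)\,\pi(|i-j|/2)\le8\Pi(m)\,EZ.$$
Now use $P(Z>0)\ge(EZ)^2/EZ^2$. $\square$

\section{Quantities and Lengths}

From now on $p_0\le p<p_c$. We look for a length $m\asymp\xi$ at which two connections can be glued at a constant cost.

\subsection{Crossing length}

Put $\varepsilon_0=7^{-d}/e$, and let $\ell$ be the smallest $n\ge1$ with $W(n,3n)\le\varepsilon_0$. It is finite by Eq.(5). The boundary of $B_{3\ell}$ is covered by at most $7^d$ boxes of radius $\ell$ centred on it. Splitting a path at this boundary gives $W(\ell,3k\ell)\le e^{-1}W(\ell,3(k-1)\ell)$ for $k\ge2$. Thus $W(\ell,3k\ell)\le e^{-k}$, and $\xi\le3\ell$.

\medskip
{\bf Lemma 2.} {\it With $a_0=(d-D_0)/2\in(0,1)$, for all integers $1\le r\le s<\ell/4$,}
$$W(r,s)\ge c\,(r/s)^{a_0}. \eqno(9)$$

{\it Proof.} Let $n=4s$. With probability at least $\varepsilon_0$, a self-avoiding open path leads from $B_n$ to the boundary of $B_{3n}$. It contains a piece of diameter at least $n$ inside $\{3n/2\le|x|\le5n/2\}$. By the fractal bound with $\varepsilon=\varepsilon_0/2$, the expected number of boxes $B_r(y)$ met by this piece is at least $c(n/r)^{D_0}$.

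Each site of the piece splits the path into two arms of length at least $2s$. Hence each box is met with probability at most $W(r,s)^2$. At most $C(n/r)^d$ boxes are available, so $c(n/r)^{D_0}\le C(n/r)^dW(r,s)^2$. $\square$

\medskip
Apart from Eq.(7), the inequality $a_0<1$ is the only reason for the restriction $d\le3$.

\subsection{Gluing at a record}

Fix $a\in(a_0,1)$. An integer $n\ge1$ is a {\it record} if $j^a\pi(j)\le n^a\pi(n)$ for all integers $1\le j\le n$. Thus $1$ is a record. To a record $n$ we attach
$$m=\max\big(1,\lfloor n/(K+1)\rfloor\big),\qquad\pi_*=\pi((K+1)m).$$
Then $m\le n\le2(K+1)m$, and
$$\pi(n)\le C\pi_*,\qquad\pi(j)\le C\pi_*\Big(\frac m{1+j}\Big)^a\quad(0\le j\le3m). \eqno(10a)$$
For $n\ge K+1$ this follows from $(K+1)m\le n$, the record property and $\pi(1)\ge p_0$. For $n<K+1$ it follows from $\pi_*\ge p_0^{K+1}$. Summing, and using $a<1$, we get
$$\Pi(m)\le Cm\pi_*. \eqno(10b)$$

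{\bf Lemma 3.} {\it Let $m$ and $\pi_*$ belong to a record.}

{\it (a) Let $X,A,T\subset U\subset\Z^d$, with $X$ finite, ${\rm dist}(X,A)\ge m$ and ${\rm dist}(A,T)\ge2m$. Then}
$$P_U(X\con T)\ge\frac c{\pi_*}\,P_U(X\con A)\inf_{w\in U,\ {\rm dist}(w,A)\le m}P_U(w\con T). \eqno(11a)$$

{\it (b) For every set $Y\subset\{|x|\ge2m\}$,}
$$\max_{z\in B_{4m}}P(z\con Y)\ge c\,\pi_*\,P(B_m\con Y). \eqno(11b)$$

{\it Proof.} (a) Every path from $X$ to $A$ contains $m+1$ marks within distance $m$ of $A$. For finite $U$, combine Eqs.(6a), (8) and (10b). For the general case, first let $U$ increase with $A$ finite, and then let $A$ increase.

(b) We start with a counting argument of the type used in \cite{bcks}. Let $N$ be the number of clusters that meet both $B_m$ and $\{|x|\ge Km\}$. By BK and Eq.(7), $P(N\ge k)\le2^{-k}$, so $EN\le1$. The expected number of sites of $B_m$ in these clusters is at least $|B_m|\pi_*$. By Cauchy-Schwarz, its square is at most $EN\sum_{x,y\in B_m}\tau(x-y)$. Therefore
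$$\sum_{|y|\le2m}\tau(y)\ge|B_m|\,\pi_*^2. \eqno(11c)$$

Now apply Eq.(6b) in a large box $U$, with $X=Y\cap U$, $A=B_m$ and $V=B_{4m}$. Each path $\gamma$ contains $m+1$ marks in $B_{2m}$. Lemma 1 with $T=\{z\}$ gives
$$\sum_{z\in B_{4m}}P_U(z\con\gamma)\ge\frac m{8\Pi(m)}\min_{w\in B_{2m}}\sum_{z\in B_{4m}}P_U(z\con w).$$
As $U$ increases to $\Z^d$, the limit of the right side is at least $cm^d\pi_*$, by Eqs.(10b) and (11c). Hence $\sum_{z\in B_{4m}}P(z\con Y)\ge cm^d\pi_*P(B_m\con Y)$, which implies Eq.(11b). $\square$

\subsection{Records reach the correlation length}

{\bf Lemma 4.} {\it There is a record for which $m\asymp\xi$. For this record,}
$$v(n)\le C\pi_*e^{-n/\xi}\qquad(n\ge3m). \eqno(12)$$

{\it Proof.} Take any record first. Apply Eq.(11a) with $X=\{0\}$, $A=\{x_1=j+m\}$ and $T=H_{j+k+m}$, where $j,k\ge2m$. This gives
$$v(j+k+m)\ge(c/\pi_*)\,v(j+m)\,v(k+m).$$
So $f(k)=c\,v(k+m)/\pi_*$ satisfies $f(k)^i\le f(ik)$ for all $i\ge1$. Taking $i$-th roots and letting $i\to\infty$ gives $f(k)\le e^{-k/\xi}$. Since $v(3m)\ge\pi(3m)/2d\ge\pi_*/2d$, the case $k=2m$ yields $e^{-2m/\xi}\ge c$. Thus $m\le C\xi$, and Eq.(12) follows.

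It remains to find a large record. Let $n$ be a record and $M\ge2$ an integer with $20Mn<\ell$. Apply Eq.(11b) to $Y=\{|x|\ge Mn+4m\}$, and then Eqs.(9) and (10a):
$$\pi(Mn)\ge c\,\pi_*W(m,Mn+4m)\ge c'M^{-a_0}\pi(n).$$
Here $c'$ depends on neither $M$ nor $n$. Fix $M$ such that $c'M^{a-a_0}>1$. Then $(Mn)^a\pi(Mn)>n^a\pi(n)$, so there is another record in $(n,Mn]$. Starting from $n=1$, we reach a record $n\ge\ell/(20M)$. For it, $m\ge c\ell\ge c\xi/3$. $\square$

\medskip
We keep this record from now on and put $\mu=m/\xi\asymp1$.

The correlation length in \cite{stauffer} is a cluster radius, of the order of $(\sum_x|x|^2\tau(x)/\sum_x\tau(x))^{1/2}$. It has the same order as our $\xi$. Indeed, BK gives $\tau(x)\le\pi(\lfloor|x|/2\rfloor)^2$, and $2a<d$. So Eqs.(10a) and (12) bound the two sums above by $Cm^{d+2}\pi_*^2$ and $Cm^d\pi_*^2$. The lower bounds follow from Eq.(11c), since the sites with $|x|\le\varepsilon m$ contribute at most half of it when $\varepsilon$ is small and $m$ large. For bounded $m$ they are trivial.

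\section{Finite-Size Scaling}

\subsection{From a box to a plane}

Let $u(t)=P(B_m\con H_t)$. For $n\ge7m$, Eqs.(11b) and (12) give $u(n)\le Cv(n-4m)/\pi_*\le Ce^{-n/\xi}$. Since $u\le1$ and $m\le C\xi$,
$$u(t)\le Ce^{-t/\xi}\quad\hbox{for all real }t. \eqno(13)$$
The face $x_1=0$ of the cube is covered by at most $(1+L/m)^{d-1}$ boxes of radius $m$ centred on it. Thus $R_L\le(1+L/m)^{d-1}u(L)$, which is the upper bound in Theorem 1.

\medskip
{\bf Lemma 5.} {\it For all $n\ge0$,}
$$u(n)\ge ce^{-n/\xi},\qquad v(n)\ge c\pi_*e^{-n/\xi}. \eqno(14)$$

{\it Proof.} For $k\in\Z$ let $\mathbb L_k=\{x\in m\Z^d:x_1=km\}$, and put
$$g(x)=P(B_m\con B_m(x)),\qquad G(k)=G(-k)=\sum_{x\in\mathbb L_k}g(x).$$
By symmetry and Eq.(13), $g(x)\le u(|x|-m)\le Ce^{-|x|/\xi}$. Splitting a path at the plane $x_1=jm$ and using BK gives $G(j+k)\le G(j)G(k)$ for $j,k\ge1$. Hence $G(k)^i\ge G(ik)\ge\tau(ikme_1)$, and Eq.(1) gives $G(k)\ge e^{-\mu k}$. So the numbers $b_k=G(k)e^{\mu|k|}$ satisfy
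$$1\le b_k\le C(1+|k|)^{d-1}. \eqno(15)$$

For $k\ge0$ let $Z$ count the sites $x\in\mathbb L_k$ with $B_m\con B_m(x)$. Then $EZ=G(k)$ and $P(Z>0)\le u((k-1)m)$. Apply the branching argument to two counted sites $x,x'$. The branch point lies in some box $B_m(y)$ with $y\in m\Z^d$, and the case of disjoint connections is covered by $y=0$. By BK, the probability that both are counted is at most $\sum_yg(y)g(x-y)g(x'-y)$. Since $|k-i|+2|i|\ge k+|i|$,
$$EZ^2\le\sum_{i\in\Z}G(k-i)G(i)^2\le e^{-\mu k}\sum_{i\in\Z}b_{k-i}\,b_i^2\,e^{-\mu|i|}. \eqno(16)$$
Together with $(EZ)^2\le P(Z>0)\,EZ^2$ and Eq.(13), this gives
$$b_k^2\le C\sum_ib_{k-i}\,b_i^2\,e^{-\mu|i|}.$$

For $0<\delta\le\mu/2$ let $M_\delta=\sup_kb_ke^{-\delta|k|}$, which is finite by Eq.(15). Insert $b_{k-i}\le M_\delta e^{\delta k+\delta|i|}$, and bound $b_i^2$ by Eq.(15). We get $b_k^2\le CM_\delta e^{\delta k}$, with $C$ independent of $\delta$. Thus $M_\delta^2\le CM_\delta$, and letting $\delta\to0$ shows that $b_k\le C$.

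Eq.(16) now gives $EZ^2\le Ce^{-\mu k}$, so $u((k-1)m)\ge(EZ)^2/EZ^2\ge ce^{-\mu k}$. This is the bound on $u$. Finally, Eq.(11b) with $Y=H_{n+4m}$ gives $v(n)\ge c\pi_*u(n+4m)$. $\square$

\subsection{Staying inside the cube}

So far the paths could wander freely in the transverse directions. Let $U$ be the tube $\{x:|x_i|\le L/4\hbox{ for }2\le i\le d\}$.

\medskip
{\bf Lemma 6.} {\it There is a constant $C_0$ such that, for $L\ge C_0m$,}
$$P_U(B_m\con H_{L+m})\ge ce^{-L/\xi}. \eqno(17)$$

{\it Proof.} By Eqs.(12) and (14), there is a constant integer $Q\ge3$ with $\pi(Qn)\le2d\,v(Qn)\le v(n)/2$ for all $n\ge m$. So the origin reaches the plane $x_1=n$ inside $B_{Qn}$ with probability at least $v(n)/2$. For signs $\sigma_2,\dots,\sigma_d$ let
$$A_\sigma=\{x\in B_{Qn}:x_1=n,\ \sigma_ix_i\ge0\hbox{ for }2\le i\le d\}.$$
By reflection symmetry,
$$P_{B_{Qn}}(0\con A_\sigma)\ge2^{-d}v(n)\ge c\pi_*e^{-n/\xi}. \eqno(18)$$

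Take $J=24Q$ and $n=m+\lceil(L+m)/J\rceil$. If $C_0$ is large, then
$$n\ge24m,\qquad3Qn\le L/4,\qquad J(n-m)\ge L+m,\qquad Jn\le L+Cm.$$
In particular $Jm\le Qn$. We claim that for $1\le j\le J$, and every $w$ with $|w_i|\le2Qn-jm$ for all $i\ge2$,
$$P_U\big(w\con H_{w_1+j(n-m)}\big)\ge c^j\pi_*e^{-jn/\xi}. \eqno(19)$$

For $j=1$ this follows from Eq.(18), because $B_{Qn}(w)\subset U$. Suppose it holds for some $j<J$, and let $w$ satisfy the condition for $j+1$. Choose the signs $\sigma_i$ pointing from $w$ towards the axis of the tube, and put $A=w+A_\sigma$. The transverse coordinates in $A$ have absolute value at most $\max(|w_i|,Qn)\le2Qn-(j+1)m$. Thus every $w'$ within distance $m$ of $A$ satisfies the condition for $j$, and it has $w_1'\ge w_1+n-m$.

Let $T=U\cap H_{w_1+(j+1)(n-m)}$. Its distance from $A$ is at least $n-2m\ge2m$. Apply Eq.(11a) with $X=\{w\}$. The factor $1/\pi_*$ there cancels the factor $\pi_*$ in Eq.(18), and the induction hypothesis bounds the infimum. This proves Eq.(19) for $j+1$.

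Finally, use Eq.(19) with $j=J$ for the marks $ie_1$, $0\le i\le m$. Eqs.(8) and (10b) then give $P_U(B_m\con H_{L+m})\ge c\,e^{-Jn/\xi}$, which implies Eq.(17). $\square$

\subsection{The prefactor}

We now prove the lower bound in Theorem 1. First let $L\ge C_0m$, with $C_0\ge4$. Let $I$ be the set of $x\in\mathbb L_{-1}$ whose transverse coordinates lie in $[L/4,3L/4]$, so that $|I|\asymp(L/m)^{d-1}$. Let $E_x$ be the event that $B_m(x)$ is connected to $H_L$ inside $x+U$. Such a path starts in $\{x_1\le0\}$, and it contains a piece that spans the cube.

Let $Z=\sum_{x\in I}1_{E_x}$ and $\lambda=(L/m)^{d-1}e^{-L/\xi}$. Then $\lambda\le C$, and $EZ\ge c\lambda$ by Lemma 6. The branching argument, applied to $H_L$ and the two boxes, gives
$$P(E_x\cap E_{x'})\le u(L+m)^2+\sum_{y\in m\Z^d}g(y-x)\,g(y-x')\,u(L-y_1). \eqno(20)$$
Sum over $x,x'\in I$, and group the sites $y$ according to $y_1=(i-1)m$. By Eqs.(13) and (15),
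$$EZ^2\le C\lambda^2+C|I|\,e^{-L/\xi}\sum_{i\in\Z}G(i)^2e^{\mu i}\le C\lambda.$$
Hence $R_L\ge(EZ)^2/EZ^2\ge c\lambda$. As $m\asymp\xi$, this proves the lower bound for $L\ge C_1\xi$, where $C_1$ is a constant.

For $L<C_1\xi(p)$ we need only show $R_L(p)\ge c$. If $L\ge C_1\xi(p_0)$, continuity gives $p'\in[p_0,p]$ with $L=C_1\xi(p')$, and then $R_L(p)\ge R_L(p')\ge c$. If $L<C_1\xi(p_0)$, a straight line gives $R_L(p)\ge p_0^L\ge c$. This completes the proof of Theorem 1. $\square$

\section{Cell-to-Cell Renormalisation}

To prove Theorem 2 we compare cells of sides $L$ and $2L$ at the same $p$. Doubling the cell squares the exponential in Eq.(2), but it changes the prefactor only by a bounded factor. A law of the form (4) cannot behave in this way.

Suppose that $\Delta_L\to0$ and $\Delta_{2L}\to0$ along a sequence $L\to\infty$. Choose fits $(a_L,b_L)$ and $(a_{2L},b_{2L})$ whose errors tend to zero. For a fixed integer $t\ge1$ and large $L$, there is $p_L(t)\in(p_0,p_c)$ with $L/\xi(p_L(t))=t$. Put
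$$x_L(t)=\frac{a_L-p_L(t)}{b_L},\qquad y_L(t)=\frac{a_{2L}-p_L(t)}{b_{2L}}.$$
Then $y_L(t)=\alpha_Lx_L(t)+\beta_L$, where $\alpha_L$ and $\beta_L$ do not depend on $t$.

For each sufficiently large $t$, Theorem 1 keeps $R_L(p_L(t))$ and $R_{2L}(p_L(t))$ away from $0$ and $1$ as $L\to\infty$. So $x_L(t)$ and $y_L(t)$ are bounded. Along a diagonal subsequence they converge, for all these $t$, to limits $x=x(t)$ and $y=y(t)$ with
$$F(-x)\asymp t^{d-1}e^{-t},\qquad F(-y)\asymp t^{d-1}e^{-2t}. \eqno(21)$$
Both limits tend to infinity with $t$. Taking two values of $t$ with different $x(t)$ shows that $\alpha_L$ and $\beta_L$ converge too. Hence $y=\alpha x+\beta$ with $\alpha>0$.

Eqs.(4) and (21) give, as $t\to\infty$,
$$\Psi(x)+\theta\ln x=t-(d-1)\ln t+O(1), \eqno(22a)$$
$$\Psi(\alpha x+\beta)+\theta\ln x=2t-(d-1)\ln t+O(1). \eqno(22b)$$
The first equation implies $\ln t=q\ln x+O(1)$. Subtracting twice the first from the second, we find
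$$\Psi(\alpha x+\beta)-2\Psi(x)=\big[\theta+(d-1)q\big]\ln x+O(1). \eqno(22c)$$
The left side is a polynomial in $x$. It cannot grow like a positive multiple of $\ln x$ along a sequence $x\to\infty$. This contradiction proves the first statement of Theorem 2. The second follows because convergence to a continuous distribution function is uniform. $\square$

\medskip
The prefactor is what decides the matter. The exponential in Eq.(3) alone would allow a Gaussian if $\nu=2$, and the proof needs no information about $\nu$.

\section{Future Directions}

Theorem 1 concerns $p<p_c$ and determines the scaling function only up to constant factors. It does not show that a scaling limit exists. Theorem 2 excludes a good fit at two sizes $L$ and $2L$, but not along an arbitrarily sparse sequence of sizes.

We treated bonds because the gluing inequality is quoted for bonds. In four and five dimensions Eq.(2) should remain true, but Lemma 2 would no longer give an exponent below one. In high dimensions the answer should be different: there the number of spanning clusters near $p_c$ is large, and a Gumbel law is predicted in Pete's appendix to \cite{as}.

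\end{document}
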